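\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times,enumitem}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\ga}{{\mathbf G}_a}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Bez}{\operatorname{Bez}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\adeles}{{\mathbf A}_k^{\Sigma}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{questionintro}[thmintro]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
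\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Rational functions, additive group actions\\ and strong approximation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the variety of degree $d$ self-maps of the projective line is flexible in characteristic zero, and we determine the adelic closure of the rational points on the level sets of the resultant. It follows that maps with everywhere good reduction are Zariski dense in every degree. The same methods show that every unimodular lattice has a basis whose Gram matrix is a Hankel matrix.
\end{abstract}

\section{Introduction}
Let $k$ be a field of characteristic zero and let $d \geq 1$ be an integer. A morphism $\pone \to \pone$ of degree $d$ is given by a pair $(f,g)$ of binary forms of degree $d$ with non-zero resultant, and the pair is unique up to a scalar. Such morphisms are therefore parameterized by the smooth affine variety
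\[
\Rat_d := {\mathbb P}^{2d+1} \smallsetminus \{\Res = 0\}.
\]
For $r \in k^{\times}$, let $V_d^r \subset \A^{2d+2}$ be the hypersurface $\Res(f,g) = r$, and put $V_d := V_d^1$. The projection $V_d \to \Rat_d$ is a torsor under the group $\mu_{2d}$ of roots of unity.

When $d = 1$ this torsor is $\SL_2 \to \PGL_2$, and both its geometry and its arithmetic are governed by elementary matrices. They provide actions of the additive group $\ga$ that move any point to any other, and they are the reason that $\SL_2(\Z)$ is dense in $\SL_2(\widehat{\Z})$. For arbitrary $d$, changes of coordinates in source and target give an action of $\PGL_2 \times \PGL_2$ on $\Rat_d$. This action is still transitive for $d = 2$, but it cannot have a dense orbit once $d \geq 3$.

Following \cite{AFKKZ}, call a smooth affine variety {\em flexible} if each of its tangent spaces is spanned by velocity vectors of $\ga$-actions. We study the following question.

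\begin{questionintro}
\label{q:main}
Suppose $d \geq 3$. Is $\Rat_d$ flexible? Are the integral points of $V_d$ dense, for the Zariski topology or for the adelic one?
\end{questionintro}

The geometric half of the question comes from Oka theory. The topology of spaces of rational functions has been understood since the work of Segal \cite{Segal}, but less is known about holomorphic or algebraic maps into them. A flexible variety is algebraically elliptic in the sense of Gromov \cite{Gromov}, and an elliptic complex manifold satisfies the Oka principle. Hanysz \cite{Hanysz} raised the problem of deciding which of the properties studied in Oka theory hold for $\Rat_d(\cplx)$. He observed that $\Rat_2(\cplx)$ is an Oka manifold, being homogeneous, and he proved that $\Rat_3(\cplx)$ is strongly dominable and $\cplx$-connected.

The arithmetic half comes from dynamics. Let $\mathrm{M}_d$ be the quotient of $\Rat_d$ by conjugation; it has dimension $2d-2$ for $d \geq 2$ \cite{SilvermanModuli}. The naive analog of Shafarevich's finiteness theorem fails for self-maps of $\pone$, since every monic polynomial with integer coefficients has everywhere good reduction. To measure this failure, Silverman \cite{SilvermanShaf} introduced the {\em Shafarevich dimension}. It is the largest dimension attained, as the number field and the finite set of bad places vary, by the Zariski closure in $\mathrm{M}_d$ of the maps having good reduction at all other places. Petsche and Stout \cite{PetscheStout} proved that this closure is all of $\mathrm{M}_2$ when $d = 2$. The problem of computing the dimension in general is recorded in the survey \cite{Survey}. For large $d$, the lower bounds we know of in the literature are about half of $\dim \mathrm{M}_d$.

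We answer both halves of Question~\ref{q:main}, beginning with the geometric one.

\begin{thmintro}[See Theorems~\ref{thm:parallel} and \ref{thm:flexible}]
\label{thmintro:flexible}
For every $d \geq 1$, there are $2d+1$ explicit $\ga$-actions on $V_d$ whose velocity fields trivialize the tangent bundle. The variety $\Rat_d$ is flexible, and hence algebraically elliptic. If $k$ is algebraically closed, then the automorphism group of $\Rat_d$ acts $m$-transitively for every $m$.
\end{thmintro}

The answer to the arithmetic half involves quadratic forms. Regard $f$ and $g$ as polynomials of degree at most $d$ in one variable. The {\em B\'ezout form} $\Bez(f,g)$ is the symmetric bilinear form of rank $d$ whose matrix $(c_{ij})$ is defined by
\[
\frac{f(s)g(t) - f(t)g(s)}{s-t} = \sum_{0 \leq i,j < d} c_{ij}s^it^j.
\]
Its determinant is $\epsilon \Res(f,g)$, where $\epsilon := (-1)^{d(d-1)/2}$. Cazanave \cite{Cazanave} showed that this form and the resultant classify pointed rational functions over $k$ up to chains of homotopies parameterized by $\A^1$. Over a number field the local invariants of a quadratic form obey a reciprocity law, which obstructs approximation on $V_d^r$. We prove that there is no other obstruction. Given a finite set $\Sigma$ of places, write $\adeles$ for the ring of ad\`eles with the components in $\Sigma$ removed.

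\begin{thmintro}[See Theorem~\ref{thm:approximation}]
\label{thmintro:approximation}
Let $k$ be a number field, $\Sigma$ a non-empty finite set of places, and $r \in k^{\times}$. A point $(F_v) \in V_d^r(\adeles)$ lies in the closure of $V_d^r(k)$ if and only if the forms $\Bez(F_v)$, $v \notin \Sigma$, are the localizations of a single form over $k$ of determinant $\epsilon r$. This condition always holds if $d \geq 3$ and $\Sigma$ contains a place that is not complex.
\end{thmintro}

\begin{thmintro}[See Theorem~\ref{thm:shafarevich}]
\label{thmintro:shafarevich}
For every $d \geq 2$, the set $V_d(\Z)$ is dense in $V_d(\widehat{\Z})$. The degree $d$ self-maps of $\pone_{\Q}$ with good reduction at every prime are Zariski dense in $\Rat_d$. In particular, the Shafarevich dimension in degree $d$ is $2d-2$.
\end{thmintro}

\begin{remintro}
For a fixed monic $f$, the equation $\Res(f,g) = 1$ asks for a unit of norm one in $\Z[t]/(f)$, so Dirichlet's theorem offers another route to Zariski density. It does not give approximation, because the fibers of $(f,g) \mapsto f$ are generically tori times affine lines, and strong approximation fails for tori. The actions constructed below move $f$ and $g$ simultaneously. We prove nothing here about the Shafarevich dimension for ${\mathbb P}^N$ with $N \geq 2$.
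\end{remintro}

The proof of Theorem~\ref{thmintro:approximation} also gives information about integral quadratic forms. Recall that a {\em Hankel matrix} is one whose $(i,j)$ entry depends only on $i+j$. Scharlau \cite{Scharlau} and Waterhouse \cite{Waterhouse} showed that every non-degenerate form over a number field is a scaled trace form. Kr\"uskemper \cite{Kruskemper} showed that every integral lattice is a scaled trace form on an ideal of some order $\Z[\theta]$. For unimodular lattices, we show that the ideal can be taken to be the order itself.

\begin{thmintro}[See Theorem~\ref{thm:hankel}]
\label{thmintro:hankel}
Every unimodular lattice has a basis whose Gram matrix is a Hankel matrix. More precisely, it is isometric to $\Z[\theta]$ equipped with the form $\Tr(uxy/f'(\theta))$, where $\theta$ is an algebraic integer with minimal polynomial $f$ and $u$ is a unit of $\Z[\theta]$.
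\end{thmintro}

There is no hypothesis on the signature, and the conclusion concerns the lattice rather than its genus. It applies, for instance, to the Leech lattice.

\subsubsection*{Outline of the method}
We use two constructions of $\ga$-actions. For the first, in Section~\ref{ss:flows}, we write a power of a linear form as a combination of $f$ and $g$, and then add a multiple of the cofactors to $(f,g)$. The cofactors are unchanged by this operation, so it defines a group action, and Theorem~\ref{thmintro:flexible} follows from a short computation of velocities.

Flexibility does not by itself control orbits over a non-closed field, and the B\'ezout form shows that there can be several. In Section~\ref{ss:frames} we therefore pass to a variety of rational functions whose B\'ezout form has been identified with a fixed form. On suitable open subsets of this variety, $\SL_2$ acts on two consecutive vectors of a Gram--Schmidt basis. Its root subgroups extend to the whole variety after a change of time. Witt's chain equivalence argument then shows that the resulting actions, together with one more, are transitive on points over every field (Proposition~\ref{prop:transitive}). The use of Hankel matrices and the reduction to degree two follow Cazanave \cite{Cazanave}. What is new is that the chains of homotopies are replaced by finitely many group actions defined over the ground field. Once this is done, approximation is proved just as it is for $\SL_2$.

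\subsubsection*{Conventions}
All fields have characteristic zero unless we say otherwise. We denote by $S_n$ the space of binary forms of degree $n$, and identify it with the space of polynomials in $t$ of degree at most $n$ when convenient. The resultant is the Sylvester determinant, normalized so that $\Res(f,g) = \prod_{f(\alpha) = 0} g(\alpha)$ for monic $f$. A {\em form} is a non-degenerate symmetric bilinear form, and its determinant is taken modulo squares unless a basis is given. A {\em unimodular lattice} is a non-zero free $\Z$-module of finite rank with an integral form of determinant $\pm 1$. Our reference for forms over local and global fields is \cite{OMeara}.

\section{Proofs of the main results}

\subsection{B\'ezout flows and flexibility}
\label{ss:flows}
The first construction does not require the two degrees to agree. Let $d,e \geq 1$, put $n = d+e$, choose $r \in k^{\times}$, and let $V \subset S_d \oplus S_e$ be the hypersurface $\Res = r$. The resultant is homogeneous of degree $n$, so Euler's formula gives
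\begin{equation}
\label{eqn:euler}
(\mathrm{d}\Res)_F(F) = nr \neq 0 \qquad \text{for } F \in V.
\end{equation}
Thus $V$ is smooth of dimension $n+1$. For pairs of binary forms $F = (f,g)$ and $G = (a,b)$, we write $F \wedge G := fb - ga$.

\subsubsection*{The flows}
\begin{construction}
\label{construction:flow}
Let $\ell \in S_1$ be non-zero. For $F \in V$, the linear map
\[
S_{d-1} \oplus S_{e-1} \longrightarrow S_{n-1}, \qquad G \longmapsto F \wedge G
\]
has determinant $\pm \Res(F) = \pm r$. Hence there is a unique pair $G_{\ell}(F)$ with
\[
F \wedge G_{\ell}(F) = \ell^{\,n-1},
\]
and its coefficients are regular functions on $V$ by Cramer's rule. We set
\[
\beta_{\ell}(c,F) := F + c\,\ell\, G_{\ell}(F) \in S_d \oplus S_e.
\]
\end{construction}

\begin{lem}
\label{lem:flow}
The morphism $\beta_{\ell}$ is an action of $\ga$ on $V$, and $G_{\ell}$ is constant on its orbits.
\end{lem}

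\begin{proof}
As $V$ is reduced, we may argue with points over an algebraic closure of $k$. Put $G = G_{\ell}(F)$ and $F_c = F + c\ell G$. Since $G \wedge G = 0$, we have
\begin{equation}
\label{eqn:cofactor}
F_c \wedge G = \ell^{\,n-1}.
\end{equation}
A common zero in $\pone$ of the two components of $F_c$ must therefore be the zero of $\ell$. At that point $F_c$ agrees with $F$, which does not vanish. So the polynomial $c \mapsto \Res(F_c)$ has no root. It is then constant, and $F_c \in V$ for all $c$. By uniqueness of cofactors, \eqref{eqn:cofactor} says that $G_{\ell}(F_c) = G$. It follows that $\beta_{\ell}(c',F_c) = F_{c+c'}$.
\end{proof}

\begin{ex}
For $d = e = 1$, $F = (x,y)$ and $\ell = y$, the orbit is $(x - cy,y)$, so we recover elementary matrices. For $d = e = 3$, $F = (x^3,y^3)$ and $\ell = x+y$, the lemma says that
\[
x^3 - c(x+y)(10x^2+5xy+y^2) \qquad \text{and} \qquad y^3 + c(x+y)(x^2+5xy+10y^2)
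\]
have resultant $1$ for every $c$.
\end{ex}

\begin{thm}
\label{thm:parallel}
If $\ell_0,\ldots,\ell_n \in S_1$ are pairwise linearly independent, then the velocity fields of the actions $\beta_{\ell_0},\ldots,\beta_{\ell_n}$ form a basis of every tangent space of $V$.
\end{thm}

\begin{proof}
Let $F = (f,g)$ be a geometric point of $V$, and consider the linear map
\[
w_F \colon S_d \oplus S_e \longrightarrow S_n, \qquad \dot{F} \longmapsto F \wedge \dot{F}.
\]
If $f\dot{g} = g\dot{f}$, then $f$ divides $\dot{f}$, because $f$ and $g$ are coprime. Comparing degrees, we see that the kernel of $w_F$ is the line spanned by $F$. By \eqref{eqn:euler} this line is transverse to $T_FV$. Both $T_FV$ and $S_n$ have dimension $n+1$, so $w_F$ restricts to an isomorphism between them.

The velocity of $\beta_{\ell}$ at $F$ is $\ell G_{\ell}(F)$, which $w_F$ sends to $\ell^n$. The powers $\ell_0^n,\ldots,\ell_n^n$ form a basis of $S_n$: their determinant in the monomial basis is a Vandermonde determinant times a product of binomial coefficients.
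\end{proof}

\subsubsection*{Descent to the space of maps}
A smooth variety $X$ is {\em algebraically elliptic} if there are a vector bundle $E \to X$ and a morphism $E \to X$ that is the identity on the zero section and whose restriction to each fiber is a submersion at the origin. If finitely many $\ga$-actions span every tangent space of $X$, then composing them gives such a morphism on a trivial bundle.

\begin{thm}
\label{thm:flexible}
For every $d \geq 1$, there are finitely many $\ga$-actions on $\Rat_d$ whose velocity fields span every tangent space. In particular, $\Rat_d$ is flexible and algebraically elliptic. If $k$ is algebraically closed, then the group generated by all $\ga$-actions on $\Rat_d$ acts $m$-transitively for every $m$.
\end{thm}

\begin{proof}
Take $e = d$ and $r = 1$. The actions $\beta_{\ell}$ need not commute with $\mu_{2d}$, so we rescale them by invariant functions; that is, we pass to replicas in the sense of \cite{AFKKZ}. For a linear form $\lambda$ on $S_{d-1} \oplus S_{d-1}$, put
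\[
\beta_{\ell,\lambda}(c,F) := F + c\,\lambda(G_{\ell}(F))^{2d-2}\,\ell\,G_{\ell}(F).
\]
This is a $\ga$-action on $V_d$ by Lemma~\ref{lem:flow}. If $\zeta^{2d} = 1$, then $G_{\ell}(\zeta F) = \zeta^{-1}G_{\ell}(F)$. Replacing $F$ by $\zeta F$ therefore multiplies the second summand by $\zeta^{-(2d-1)} = \zeta$. So $\beta_{\ell,\lambda}$ commutes with $\mu_{2d}$ and descends to $\Rat_d = V_d/\mu_{2d}$.

Let $\ell$ run through $2d+1$ pairwise independent linear forms, and let $\lambda$ run through a basis of the dual of $S_{d-1} \oplus S_{d-1}$. Since $G_{\ell}(F)$ is never zero, Theorem~\ref{thm:parallel} shows that the velocities of the $\beta_{\ell,\lambda}$ span every tangent space of $V_d$. The same then holds on $\Rat_d$, because the quotient map is \'etale and surjective. Finally, by \cite[Theorem 0.1]{AFKKZ}, on a smooth irreducible flexible affine variety of dimension at least $2$ over an algebraically closed field of characteristic zero, the group generated by the $\ga$-actions is $m$-transitive for every $m$.
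\end{proof}

\begin{rem}
Some restriction on the characteristic is needed in Theorem~\ref{thm:parallel}. In characteristic $2$, the variety $V_2$ is singular at $(x^2,y^2)$.
\end{rem}

\subsection{Hankel frames and strong approximation}
\label{ss:frames}
Let $M$ be a $k$-vector space of dimension $d$ with a form $\langle -,- \rangle$, and let $\omega$ be a non-zero element of $\Lambda^d M$. The {\em volume} of an ordered basis of $M$ is the exterior product of its members. All bases of volume $\omega$ have the same Gram determinant, which we denote by $\disc(\omega) \in k^{\times}$.

\subsubsection*{Cyclic pairs}
\begin{defn}
Let $Z = Z(M,\omega)$ be the scheme of pairs $(A,v)$, where $A$ is a self-adjoint endomorphism of $M$ and $v \in M$, such that
\[
v \wedge Av \wedge \cdots \wedge A^{d-1}v = \omega.
\]
For $0 \leq j \leq d$, let $W_j$ be the span of $v,Av,\ldots,A^{j-1}v$, and let $D_j$ be the Gram determinant of these $j$ vectors. Let $Z^{\circ} \subset Z$ be the open subset on which all the $D_j$ are invertible.
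\end{defn}

The left side of the defining equation is homogeneous of degree $d$ in $v$, so $Z$ is a smooth affine hypersurface. Note that $D_0 = 1$ and $D_d = \disc(\omega)$.

By a {\em Hankel frame} we mean a basis $e_0,\ldots,e_{d-1}$ of volume $\omega$ whose Gram matrix has the shape $(m_{i+j})$. Equivalently, it is an isomorphism $\varphi\colon S_{d-1} \to M$, $t^j \mapsto e_j$, of the prescribed volume, such that $\langle \varphi(p),\varphi(q) \rangle = \Lambda(pq)$ for some linear form $\Lambda$ on $S_{2d-2}$. Let $Y$ be the scheme of Hankel frames.

\begin{lem}
\label{lem:frames}
Sending $(A,v)$ to the frame $(A^jv)_{0 \leq j < d}$ and the scalar $\langle A^dv,A^{d-1}v \rangle$ defines an isomorphism $Z \cong Y \times \A^1$.
\end{lem}

\begin{proof}
Self-adjointness gives $\langle A^iv,A^jv \rangle = \langle A^{i+j}v,v \rangle$, so the frame is a Hankel frame. Conversely, suppose we are given a frame with Gram matrix $(m_{i+j})$ and one further scalar $m_{2d-1}$. Put $v = e_0$, and define $A$ by
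\[
\langle Ae_i,e_j \rangle = m_{i+j+1} \qquad (0 \leq i,j < d).
\]
Then $A$ is self-adjoint and $Ae_i = e_{i+1}$ for $i < d-1$. These two constructions are mutually inverse over any $k$-algebra.
\end{proof}

The formula $(\rho_c p)(t) = (1+ct)^n p\bigl(t/(1+ct)\bigr)$ defines a unipotent action of $\ga$ on $S_n$, compatible with multiplication of forms. Hence $\varphi \mapsto \varphi \circ \rho_c$ is an action on $Y$. We let it act on $Z \cong Y \times \A^1$ through the first factor, and continue to call it $\rho$. The next lemma is a form of Gundelfinger's theorem on binary forms (see \cite{Kung}).

\begin{lem}
\label{lem:generic}
Let $K$ be a field extension of $k$ and $z \in Z(K)$. Then $\rho_c(z) \in Z^{\circ}(K)$ for all but finitely many $c \in K$. In particular, $Z^{\circ}$ is dense in $Z$.
\end{lem}

\begin{proof}
Let $\varphi$ and $\Lambda$ be attached to $z$, and fix $1 \leq i \leq d$. We must show that the polynomial $D_i(\rho_c z)$ in $c$ is non-zero. The first $i$ vectors of the frame of $\rho_c(z)$ are the images under $\varphi$ of $(1+ct)^{d-i}p_l$ for $0 \leq l < i$, where $p_l = t^l(1+ct)^{i-1-l}$. The bases $(p_l)$ and $(t^l)$ of $S_{i-1}$ differ by a unitriangular matrix, so
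\[
D_i(\rho_c z) = \det \Bigl( \Lambda\bigl( (1+ct)^{2d-2i}\,t^j\,p_l \bigr) \Bigr)_{0 \leq j,l < i}.
\]
Put $m = 2d-1-i$ and $\psi_j(c) = \Lambda\bigl(t^j(1+ct)^m\bigr)$ for $0 \leq j < i$. For $l < i$, the $l$-th derivative of $\psi_j$ is
\[
m(m-1)\cdots(m-l+1)\,\Lambda\bigl( (1+ct)^{2d-2i}\,t^j\,p_l \bigr).
\]
As $m \geq i-1$, the numerical factor is non-zero. Thus $D_i(\rho_c z)$ is a non-zero constant multiple of the Wronskian of $\psi_0,\ldots,\psi_{i-1}$.

Suppose this Wronskian vanishes identically. Since the characteristic is zero, the polynomials $\psi_j$ are then linearly dependent over $K$. So there is a non-zero $q$ of degree less than $i$ with $\Lambda(q\,(1+ct)^m) = 0$ for all $c$. Expanding in $c$ gives $\Lambda(qt^l) = 0$ for $0 \leq l \leq m$. As $m \geq d-1$, the non-zero vector $\varphi(q)$ is orthogonal to all of $M_K$, a contradiction.

Applying this over an algebraic closure, we see that every geometric point of $Z$ lies on an orbit of $\rho$ that meets $Z^{\circ}$. This gives the density statement.
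\end{proof}

\subsubsection*{Actions on two adjacent vectors}
Assume $d \geq 2$ and $1 \leq i \leq d-1$. Put $\delta_i := \prod_{j \neq i} D_j$, and let $Z_i \supset Z^{\circ}$ be the open subset on which $\delta_i$ is invertible. Let $B_i$ be the scheme of bases $b_1,\ldots,b_d$ of volume $\omega$ whose members are pairwise orthogonal, with the possible exception of the pair $b_i,b_{i+1}$. The following lemma is a variant of the three-term recurrence for orthogonal polynomials.

\begin{lem}
\label{lem:chart}
There is an isomorphism $Z_i \cong B_i \times \A^{d-1}$ under which $b_j \in A^{j-1}v + W_{j-1}$ for every $j$. In particular, $D_j$ is the Gram determinant of $b_1,\ldots,b_j$.
\end{lem}

\begin{proof}
Let $(A,v)$ be a point of $Z_i$ with values in a $k$-algebra. The form is non-degenerate on $W_j$ for every $j \neq i$. For $j \neq i+1$, let $b_j$ be the unique vector in $A^{j-1}v + W_{j-1}$ orthogonal to $W_{j-1}$. Let $b_{i+1}$ be the unique vector in $Ab_i + W_{i-1}$ orthogonal to $W_{i-1}$; it lies in $A^iv + W_i$. Then $b = (b_1,\ldots,b_d)$ is a point of $B_i$, the vectors $b_1,\ldots,b_j$ span $W_j$, and
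\begin{equation}
\label{eqn:recurrence}
v = b_1, \qquad Ab_j - b_{j+1} \in W_j \quad (j < d,\ j \neq i), \qquad Ab_i - b_{i+1} \in W_{i-1}.
\end{equation}

Conversely, start from a point $b$ of $B_i$, define $W_j$ to be the span of $b_1,\ldots,b_j$, and suppose that a self-adjoint $A$ and a vector $v$ satisfy \eqref{eqn:recurrence}. By induction, $A^{j-1}v \in b_j + W_{j-1}$ for all $j$, so $(A,v)$ is a point of $Z$. The Gram matrix of $b$ is invertible and block diagonal, so $D_j$ is invertible for $j \neq i$. Thus $(A,v)$ lies in $Z_i$, and the construction of the previous paragraph returns $b$.

It remains to describe, for a given $b$, the self-adjoint $A$ that satisfy \eqref{eqn:recurrence}. For $j \neq i$, the submodule $W_j$ is the orthogonal complement of $b_{j+1},\ldots,b_d$. Hence the conditions on $A$ in \eqref{eqn:recurrence} are equivalent to
\[
\langle Ab_j,b_l \rangle = \langle b_{j+1},b_l \rangle \qquad \text{whenever } j < l \text{ or } j = l = i.
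\]
These equations prescribe every entry of the symmetric matrix $(\langle Ab_j,b_l \rangle)$ except the diagonal entries with $j \neq i$, which are arbitrary. Those $d-1$ entries are the coordinates on $\A^{d-1}$.
\end{proof}

\begin{construction}
\label{construction:actions}
Let $\SL_2 \times \ga^{d-1}$ act on $Z_i \cong B_i \times \A^{d-1}$ as follows. The group $\SL_2$ acts on $B_i$ by linear substitutions in the pair $(b_i,b_{i+1})$, and $\ga^{d-1}$ acts on $\A^{d-1}$ by translations. By Lemma~\ref{lem:chart}, each $D_j$ with $j \neq i$ is invariant, and so is $\delta_i$.

Consider the two root subgroups of $\SL_2$ and the $d-1$ coordinate subgroups of $\ga^{d-1}$. Each corresponds to a locally nilpotent derivation $\partial$ of $k[Z][1/\delta_i]$ that kills $\delta_i$. The ring $k[Z]$ embeds in this localization, because $Z$ is reduced and $Z_i$ is dense by Lemma~\ref{lem:generic}. For large $N$, the derivation $\delta_i^N\partial$ carries a finite set of generators of $k[Z]$ into $k[Z]$, and it is still locally nilpotent. It therefore defines a $\ga$-action on all of $Z$. On $Z_i$ this is the original action with the time $c$ replaced by $c\delta_i^N$.

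Let $\mathcal{F}$ be the finite set consisting of these actions, for $1 \leq i \leq d-1$, together with $\rho$. If $d = 1$, then $Z \cong \A^1$, and we let $\mathcal{F}$ consist of the action by translations. For a field extension $K$ of $k$, let $\Gamma(K)$ be the group of permutations of $Z(K)$ generated by the members of $\mathcal{F}$ at times $c \in K$.
\end{construction}

Suppose $z \in Z_i(K)$. Then $\delta_i$ is a non-zero constant on the orbit of $z$ under $\SL_2(K) \times K^{d-1}$, and $\SL_2(K)$ is generated by its two root subgroups. Consequently
\begin{equation}
\label{eqn:orbit}
\bigl(\SL_2(K) \times K^{d-1}\bigr) \cdot z \subset \Gamma(K) \cdot z.
\end{equation}

\subsubsection*{Transitivity over an arbitrary field}
Call two ordered orthogonal bases {\em adjacent} if they have the same volume and agree outside two consecutive positions. We need Witt's chain equivalence theorem \cite{Witt} in a version that keeps track of the bases and their volumes. The proof is the usual one (cf.\ \cite[Chapter I, \S 5]{Lam}).

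\begin{lem}
\label{lem:chain}
Any two ordered orthogonal bases of $M_K$ with the same volume are joined by a finite sequence of orthogonal bases in which consecutive terms are adjacent.
\end{lem}

\begin{proof}
We use induction on $d$. If $d = 1$ the two bases are equal, so assume $d \geq 2$. Write $q(x) = \langle x,x \rangle$, and call the bases $(u_j)$ and $(u'_j)$. Replacing $(u_j,u_{j+1})$ by $(u_{j+1},-u_j)$ is an allowed move, so we may reorder a basis at the cost of some signs.

Among the bases that can be reached from $(u_j)$, choose one in which $u'_1$ has the least number $s$ of non-zero coordinates, and rename it $(u_j)$. Write $u'_1 = x_1 + \cdots + x_s$, where the $x_j$ are non-zero multiples of distinct basis vectors. Suppose $s \geq 2$. We claim that $q(x_j) + q(x_l) \neq 0$ for some $j \neq l$. For $s = 2$, this sum is $q(u'_1) \neq 0$. For $s \geq 3$, the vanishing of all such sums would give $2q(x_1) = 0$, which is impossible. Reorder the basis so that the vectors proportional to $x_j$ and $x_l$ are consecutive. Replace them by $x_j + x_l$ and an orthogonal vector in the same plane, scaled so as to preserve the volume. This lowers $s$, a contradiction.

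Hence $s = 1$. After reordering, and after a move of the form $(u_1,u_2) \mapsto (au_1,a^{-1}u_2)$, we have $u_1 = u'_1$. The remaining vectors form two orthogonal bases of $u_1^{\perp}$ with the same volume, and the inductive hypothesis applies.
\end{proof}

\begin{prop}
\label{prop:transitive}
The set $Z(k)$ is non-empty, and $\Gamma(K)$ acts transitively on $Z(K)$ for every field extension $K$ of $k$.
\end{prop}

\begin{proof}
We may assume $d \geq 2$. To a point of $Z^{\circ}(K)$, attach the orthogonal basis $(u_j)$ determined by $u_j \in A^{j-1}v + W_{j-1}$. It has volume $\omega$. Every orthogonal basis of volume $\omega$ arises in this way: regard it as a point of $B_1$ and apply Lemma~\ref{lem:chart}. In particular, $Z(k) \neq \emptyset$.

Suppose that $z,z' \in Z^{\circ}(K)$ have orthogonal bases that agree outside the positions $i$ and $i+1$; we allow the two bases to be equal. Let $b$ and $b'$ be the corresponding points of $B_i$. For $j \neq i,i+1$ we have $b_j = u_j = b'_j$. The pairs $(b_i,b_{i+1})$ and $(b'_i,b'_{i+1})$ are therefore bases of one plane, namely the orthogonal complement of the other $d-2$ vectors. They have the same volume, so they differ by an element of $\SL_2(K)$. By \eqref{eqn:orbit}, the points $z$ and $z'$ lie in one orbit of $\Gamma(K)$.

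Lemma~\ref{lem:chain} now shows that $Z^{\circ}(K)$ is contained in a single orbit. Since $K$ is infinite, Lemma~\ref{lem:generic} shows that every orbit meets $Z^{\circ}(K)$.
\end{proof}

\subsubsection*{From cyclic pairs to rational functions}
Over any commutative ring, call a pair of polynomials $(f,g)$ {\em pointed} if $f$ is monic of degree $d$ and $\deg g < d$. For such a pair, expand
\[
g/f = \sum_{j \geq 0} m_j t^{-j-1},
\]
and let $H(f,g)$ be the Hankel matrix $(m_{i+j})_{0 \leq i,j < d}$. Let $T$ be the matrix of $\Bez(f,1)$. It is symmetric, vanishes below the antidiagonal, and has ones on the antidiagonal, so $\det T = \pm 1$. We use the classical identities
\begin{equation}
\label{eqn:hermite}
\Bez(f,g) = T\,H(f,g)\,T, \qquad \det H(f,g) = \epsilon \Res(f,g).
\end{equation}
Both are polynomial identities with integer coefficients, so it suffices to check them over $\cplx$ when $f$ has distinct roots $\alpha_1,\ldots,\alpha_d$. Put $w_l = g(\alpha_l)/f'(\alpha_l)$. Then $g/f = \sum_l w_l/(t-\alpha_l)$, and hence
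\begin{equation}
\label{eqn:moments}
m_j = \sum_l w_l\alpha_l^j, \qquad \frac{f(s)g(t)-f(t)g(s)}{s-t} = \sum_l w_l\,\frac{f(s)}{s-\alpha_l}\,\frac{f(t)}{t-\alpha_l}.
\end{equation}
The first identity follows because $f(s)/(s-\alpha_l) = \sum_{i,j} T_{ij}s^i\alpha_l^j$. The second follows from $\det H = \prod_l w_l \prod_{l < l'} (\alpha_l - \alpha_{l'})^2$ and $\prod_l f'(\alpha_l) = \epsilon\prod_{l < l'} (\alpha_l - \alpha_{l'})^2$.

To $(A,v) \in Z$ we attach the pointed pair
\[
F(A,v) := \bigl( \det(t-A),\ \langle \operatorname{adj}(t-A)v,v \rangle \bigr),
\]
where $\operatorname{adj}$ is the adjugate. For this pair $m_j = \langle A^jv,v \rangle$, so its Hankel matrix is the Gram matrix of the frame $(A^jv)$. By \eqref{eqn:hermite}, its resultant is $\epsilon\disc(\omega)$. The group $\SL_2$ acts on $S_d \oplus S_d$ by taking linear combinations of the two components, and this action preserves both $\Res$ and $\Bez$.

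\begin{lem}
\label{lem:image}
Suppose $\disc(\omega) = \epsilon r$, and let $K$ be a field extension of $k$. The morphism
\[
\pi\colon \SL_2 \times Z \longrightarrow V_d^r, \qquad (\gamma,A,v) \longmapsto \gamma \cdot F(A,v),
\]
maps $\SL_2(K) \times Z(K)$ onto the set of $F \in V_d^r(K)$ with $\Bez(F) \cong M_K$. Every pointed pair in this set equals $F(A,v)$ for some $(A,v) \in Z(K)$.
\end{lem}

\begin{proof}
The image is contained in the stated set by \eqref{eqn:hermite}. Conversely, let $F = (f,g)$ belong to that set. The coefficients of $t^d$ in $f$ and $g$ do not both vanish, so after applying an element of $\SL_2(K)$ we may assume that $F$ is pointed.

By \eqref{eqn:hermite}, $M_K$ has a basis with Gram matrix $H(f,g)$. This matrix has determinant $\disc(\omega)$, so the basis has volume $\pm\omega$. Applying a reflection if necessary, we obtain a Hankel frame. By Lemma~\ref{lem:frames}, this frame and the coefficient $m_{2d-1}$ of $g/f$ determine a point $(A,v) \in Z(K)$ with $\langle A^jv,v \rangle = m_j$ for $j \leq 2d-1$.

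Write $F(A,v) = (f_1,g_1)$. Then $g/f - g_1/f_1 = O(t^{-2d-1})$ at infinity, so the polynomial $gf_1 - g_1f$ is zero. Both pairs are coprime, and $f$ and $f_1$ are monic. Hence $(f,g) = (f_1,g_1)$.
\end{proof}

\begin{rem}
Suppose two pointed pairs over $k$ have the same non-zero resultant and isometric B\'ezout forms. By Lemma~\ref{lem:image} and Proposition~\ref{prop:transitive}, they lift to points of one variety $Z$ that differ by a word in the actions of $\mathcal{F}$. Multiplying all the times in this word by a variable gives a single homotopy of pointed pairs, parameterized by $\A^1$, that joins them. In characteristic zero, the chains of homotopies in Cazanave's classification \cite{Cazanave} can thus be taken to have length one.
\end{rem}

\subsubsection*{Strong approximation}
From now on, $k$ is a number field and $\Sigma$ is a non-empty finite set of places. We write $\mathcal{O}_v$ for the ring of integers at a finite place $v$. The next argument is the classical proof of strong approximation for $\SL_2$.

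\begin{prop}
\label{prop:approximation}
If $X = Z$ or $X = \SL_2 \times Z$, then $X(k)$ is dense in $X(\adeles)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:transitive}, $X$ has a $k$-point $x_0$ and carries finitely many $\ga$-actions, defined over $k$, that generate a transitive group on $X(k_v)$ for every place $v$. For $X = \SL_2 \times Z$, we add to $\mathcal{F}$ the two root subgroups acting on the first factor. Fix a closed embedding $X \subset \A^n$, and polynomial formulas for these actions.

Let $(x_v) \in X(\adeles)$. It has a basis of neighborhoods of the form
\[
U = \prod_{v \in P} U_v \times \prod_{v \notin P \cup \Sigma} \bigl( X(k_v) \cap \mathcal{O}_v^n \bigr),
\]
where $P$ is a finite set of places disjoint from $\Sigma$ and $U_v$ is a neighborhood of $x_v$. We may take $P$ so large that $P \cup \Sigma$ contains the archimedean places, and that the coordinates of $x_0$ and the coefficients of our formulas are integral outside $P \cup \Sigma$.

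For each $v \in P$, some word in the actions, with times in $k_v$, carries $x_0$ to $x_v$. Concatenate these finitely many words, regard all the times as independent variables, and apply the result to $x_0$. This defines a morphism $\Phi\colon \A^N \to X$ whose coefficients are integral outside $P \cup \Sigma$. For each $v \in P$ we have $x_v = \Phi(c_v)$ for some $c_v \in k_v^N$: set the times in the other words equal to zero.

By strong approximation for the additive group, there is $c \in k^N$ that is arbitrarily close to $c_v$ for each $v \in P$ and is integral outside $P \cup \Sigma$. Then $\Phi(c)$ lies in $X(k) \cap U$.
\end{proof}

\begin{thm}
\label{thm:approximation}
Let $r \in k^{\times}$ and $(F_v) \in V_d^r(\adeles)$. The following conditions are equivalent:
\begin{enumerate}[noitemsep,topsep=1pt]
\item the point $(F_v)$ lies in the closure of $V_d^r(k)$;
\item there is a form $M$ over $k$ of determinant $\epsilon r$ with $M_{k_v} \cong \Bez(F_v)$ for every $v \notin \Sigma$.
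\end{enumerate}
They hold for every $(F_v)$ if $d \geq 3$ and $\Sigma$ contains a place that is not complex. They also hold for every $(F_v)$ if $d = 2$ and $r = 1$.
\end{thm}

\begin{proof}
Assume (1). Let $P$ be a finite set of places outside $\Sigma$ such that every $v \notin P \cup \Sigma$ is finite and non-dyadic, with $r \in \mathcal{O}_v^{\times}$ and $F_v$ integral. The isometry class of an invertible symmetric matrix over a local field is locally constant. So there is $F \in V_d^r(k)$, integral outside $P \cup \Sigma$, with $\Bez(F)_{k_v} \cong \Bez(F_v)$ for $v \in P$. For $v \notin P \cup \Sigma$, the two forms are unimodular over $\mathcal{O}_v$ and have the same rank and determinant. They are therefore isometric \cite[\S 92]{OMeara}. Thus $M = \Bez(F)$ satisfies (2).

Assume (2), and choose $\omega \in \Lambda^dM$ with $\disc(\omega) = \epsilon r$. Put $X = \SL_2 \times Z(M,\omega)$, embedded in an affine space, and fix $x_0 \in X(k)$. Consider a neighborhood of $(F_v)$ that imposes open conditions at the places of a finite set $P$ and integrality outside $P \cup \Sigma$. Enlarge $P$ so that $x_0$ and the polynomials defining $\pi$ are integral outside $P \cup \Sigma$. For $v \in P$, Lemma~\ref{lem:image} gives $x_v \in X(k_v)$ with $\pi(x_v) = F_v$. At the other places put $x_v = x_0$. This is an adelic point of $X$ that $\pi$ maps into the given neighborhood. By Proposition~\ref{prop:approximation} and continuity, $\pi$ maps some point of $X(k)$ into that neighborhood as well. This proves (1).

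For the remaining assertions we use the existence theorem for forms \cite[72:1]{OMeara}. Suppose that forms of rank $d$ and determinant $\epsilon r$ are given at all places of $k$, with Hasse invariant $1$ at almost all of them. Then they come from a form over $k$ of determinant $\epsilon r$ if and only if the product of their Hasse invariants is $1$. The forms $\Bez(F_v)$ have Hasse invariant $1$ for almost all $v$, since they are unimodular for almost all $v$. If $d \geq 3$, then at a real or finite place there are forms of rank $d$ and determinant $\epsilon r$ with either Hasse invariant. So if $\Sigma$ contains such a place, we can choose forms at the places of $\Sigma$ to make the product equal to $1$. Finally, if $d = 2$ and $r = 1$, then each $\Bez(F_v)$ has determinant $-1$, and we may take $M$ to be the hyperbolic plane.
\end{proof}

\begin{rem}
Suppose $\Sigma$ consists of complex places. Then condition (2) says that the product of the Hasse invariants of the $\Bez(F_v)$ is $1$. For $d \geq 3$ this is a genuine restriction. Indeed, by Proposition~\ref{prop:transitive} and Lemma~\ref{lem:image}, applied over $k_v$, every form over $k_v$ of rank $d$ and determinant $\epsilon r$ is the B\'ezout form of a point of $V_d^r(k_v)$.
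\end{rem}

\subsubsection*{Maps with everywhere good reduction}
A point of $V_d(\Z)$ defines a morphism $\pone_{\Z} \to \pone_{\Z}$ of degree $d$, that is, a self-map of $\pone_{\Q}$ with good reduction at every prime.

\begin{thm}
\label{thm:shafarevich}
For $d \geq 2$, the set $V_d(\Z)$ is dense in $V_d(\widehat{\Z})$, and its images in $\Rat_d$ and $\mathrm{M}_d$ are Zariski dense. Hence the Shafarevich dimension in degree $d$ is $2d-2$, and it is attained over $\Q$ with no bad primes.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:approximation} with $k = \Q$, $\Sigma = \{\infty\}$ and $r = 1$. The subset $V_d(\widehat{\Z})$ of the adelic space is open, and its rational points are exactly $V_d(\Z)$. This gives the first assertion.

Fix a prime $p$. The set $V_d(\Z_p)$ contains $(x^d,y^d)$, so it is a non-empty open subset of the $p$-adic manifold $V_d(\Q_p)$, which has dimension $2d+1$. A polynomial that vanishes on $V_d(\Z)$ vanishes on $V_d(\Z_p)$ by continuity. The Zariski closure of $V_d(\Z)$ therefore has dimension $2d+1$. The map $V_d \to \Rat_d$ is finite and $\Rat_d$ is irreducible of dimension $2d+1$, so the image of $V_d(\Z)$ is dense in $\Rat_d$. It is then dense in the quotient $\mathrm{M}_d$.
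\end{proof}

\subsubsection*{Unimodular lattices}
Proposition~\ref{prop:approximation} holds for $Z$ without any reciprocity condition and without any hypothesis at the places of $\Sigma$. This is what allows us to treat definite lattices.

\begin{thm}
\label{thm:hankel}
Let $L$ be a unimodular lattice of rank $d$. There is a pointed pair $(f,g)$ of integer polynomials, with $f$ irreducible and $\Res(f,g) = \pm 1$, such that $L$ has a basis with Gram matrix $H(f,g)$. If $\theta$ is a root of $f$, then $u = g(\theta)$ is a unit of $\Z[\theta]$, and $L$ is isometric to $\Z[\theta]$ with the form $\Tr(uxy/f'(\theta))$.
\end{thm}

\begin{proof}
Put $M = L \otimes \Q$, and let $\omega$ generate $\Lambda^d L$, so that $\disc(\omega) = \pm 1$. Write $L_p = L \otimes \Z_p$. Call a point $(A,v) \in Z(\Q_p)$ {\em integral} if $v \in L_p$ and $AL_p \subset L_p$.

We first show that integral points exist for every $p$. The lattice $L_p$ is an orthogonal sum of unimodular lattices of rank at most $2$ \cite[\S 91C]{OMeara}. Choose a basis $b_1,\ldots,b_d$ that runs through these summands in turn, and multiply one vector by a unit so that the volume is $\omega$. Define a self-adjoint $A$ by
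\[
\langle Ab_j,b_l \rangle = \langle b_{j+1},b_l \rangle \quad (j \leq l,\ j < d), \qquad \langle Ab_d,b_d \rangle = 0.
\]
It preserves $L_p$ because $L_p$ is unimodular. For $j < d$, the vector $Ab_j - b_{j+1}$ is orthogonal to $b_j,\ldots,b_d$. One of $b_j$ and $b_{j+1}$ is the first vector of a summand, so $Ab_j - b_{j+1}$ lies in the span of $b_1,\ldots,b_j$. By induction, $A^{j-1}b_1$ is congruent to $b_j$ modulo $b_1,\ldots,b_{j-1}$. Hence $(A,b_1)$ is an integral point.

At $p = 3$ we make a different choice, in order to force irreducibility. Let $f_3 \in \Z_3[t]$ be monic of degree $d$ and irreducible modulo $3$. The norm from an unramified extension is surjective on units, so there is a pointed pair $(f_3,g_3)$ over $\Z_3$ with resultant $\epsilon\disc(\omega)$. By \eqref{eqn:hermite}, $H(f_3,g_3)$ has determinant $\disc(\omega)$. Unimodular $\Z_3$-lattices have orthogonal bases and are classified by rank and determinant \cite[\S 92]{OMeara}. So $L_3$ has a basis with Gram matrix $H(f_3,g_3)$, and after a reflection of $L_3$ we may assume that its volume is $\omega$. As in the proof of Lemma~\ref{lem:image}, this basis determines a point $(A_3,v_3)$ with $F(A_3,v_3) = (f_3,g_3)$. This point is integral, because the $m_j$ lie in $\Z_3$ and $L_3$ is unimodular.

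By Proposition~\ref{prop:approximation} with $\Sigma = \{\infty\}$, there is $(A,v) \in Z(\Q)$ that is integral at every prime and satisfies $A \equiv A_3 \pmod 3$. The vectors $v,Av,\ldots,A^{d-1}v$ lie in $L$ and have volume $\omega$, so they form a basis of $L$. Put $(f,g) = F(A,v)$. These polynomials have integer coefficients, the Gram matrix of the basis is $H(f,g)$, and $\Res(f,g) = \epsilon\disc(\omega) = \pm 1$. The polynomial $f$ is irreducible because $f \equiv f_3 \pmod 3$.

The element $g(\theta) \in \Z[\theta]$ has norm $\Res(f,g) = \pm 1$, so it is a unit. By \eqref{eqn:moments}, we have $\langle A^iv,A^jv \rangle = \Tr\bigl(g(\theta)\theta^{i+j}/f'(\theta)\bigr)$. Thus $\theta^j \mapsto A^jv$ is the required isometry.
\end{proof}

\end{document}
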